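# Heegaard genus does not bound the Dehn surgery number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ and $n\ge1$ we construct infinitely many hyperbolic integer homology spheres with Heegaard genus $g$ and Dehn surgery number exactly $n$. For $g=2$ their fundamental groups have rank two and weight one. We also show that a random Heegaard splitting of fixed genus and complexity $L$ has surgery number of order at least $\sqrt L$. The only gauge-theoretic input is a theorem of Daemi, Liu and Miller Eismeier.

## 1. Introduction

Unless stated otherwise, 3-manifolds are closed, connected and oriented, and "homology sphere" means integer homology sphere. Let $d(Y,Y')$ be the least number of components of a link in $Y$ on which some Dehn surgery, with arbitrary rational slopes, gives $Y'$. This is the path metric on Thurston's Big Dehn Surgery Graph, studied by Hoffman and Walsh [HW]. The *Dehn surgery number* is $S_D(Y)=d(S^3,Y)$.

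Surgery number and Heegaard genus measure the sizes of the two standard presentations of a 3-manifold. Surgery number does not bound genus, since surgeries on knots can have arbitrarily large genus. This paper concerns the converse.

**Problem.** Is $S_D(Y)$ bounded in terms of the Heegaard genus of $Y$? Is a typical manifold of a given genus obtained by surgery on a link with few components?

The classical lower bounds for $S_D(Y)$ cannot help. They are the number of generators of $H_1(Y)$ and the *weight* of $\pi_1(Y)$, which is the least number of normal generators. Neither exceeds the genus.

### Previous results

Manifolds of weight one that are not surgery on a knot were found by Boyer–Lines [BL] and Doig [Do]. Hoffman–Walsh [HW] found hyperbolic examples, and Hom–Karakurt–Lidman [HKL] found Seifert fibered homology sphere examples. Auckly [Au] gave the first irreducible homology spheres that are not surgery on a knot. See also [LP]. All of these arguments prove only $S_D\ge2$.

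Daemi, Liu and Miller Eismeier [DLM] recently gave the first manifolds with cyclic homology and $S_D>2$. They proved that $S_D(\#^nP)=n$, where $P$ is the Poincaré sphere, and they constructed hyperbolic homology spheres with $S_D=n$. The manifold $\#^nP$ has genus $2n$, and their theorem gives no uniform bound on the genus, rank or weight of the hyperbolic examples.

To my knowledge, no manifold was known to have surgery number larger than its Heegaard genus, and no manifold of weight one was known to have $S_D>2$.

### New results

**Theorem A.** For all $g\ge2$ and $n\ge1$ there are infinitely many hyperbolic homology spheres $Y$ with Heegaard genus $g$ and $S_D(Y)=n$. When $g=2$, the group $\pi_1(Y)$ has rank two and weight one.

Every manifold of genus one is surgery on the unknot. So the pairs (genus, surgery number) that occur are exactly $(0,0)$, $(1,1)$, and all $(g,n)$ with $g\ge2$ and $n\ge1$.

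Large surgery number is also generic. Fix a Heegaard splitting with surface $\Sigma$ of genus $g\ge2$. For $f$ in the mapping class group $\mathrm{Mod}(\Sigma)$, let $N_f$ be the manifold obtained by cutting along $\Sigma$ and regluing by $f$. Let $\mathcal I\subset \mathrm{Mod}(\Sigma)$ be the Torelli group.

**Theorem B.**

1. There are a quasimorphism $Q:\mathrm{Mod}(\Sigma)\to\mathbb R$, unbounded on $\mathcal I$, and a constant $C$ such that $S_D(N_f)\ge |Q(f)|-C$ for all $f$.
2. There is $f\in\mathcal I$ with $S_D(N_{f^k})\ge k-C$ for all $k\ge1$.
3. Let $\nu$ be a finitely supported probability measure on $\mathrm{Mod}(\Sigma)$ whose support generates, as a semigroup, a subgroup containing $\mathcal I$. Let $w_L$ be the product of $L$ independent samples from $\nu$. There is $\sigma>0$ such that, for every $\varepsilon>0$,
$$\limsup_{L\to\infty}\ \mathbb P\big(S_D(N_{w_L})\le\varepsilon\sqrt L\big)\le \varepsilon/\sigma .$$

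Part 3 covers the Dunfield–Thurston model of random 3-manifolds [DT]. Thus, for each $k$, the probability that a random 3-manifold is surgery on a $k$-component link tends to zero. I know of no earlier proof of this even for $k=1$. The evident upper bound for $S_D(N_{w_L})$ is linear in $L$, and I do not determine the exact growth rate.

The *rational unknotting number* of a knot is the least number of rational tangle replacements needed to unknot it. We allow all such replacements, including those that change connectivity. Nontrivial two-bridge knots have rational unknotting number one.

**Corollary C.** There are three-bridge knots of determinant one with arbitrarily large rational unknotting number.

### Method

We follow the strategy of Hoffman and Walsh, who make a Floer-theoretic invariant escape to infinity along a family in which the classical surgery obstructions stay trivial. They use Heegaard Floer correction terms. We use Frøyshov's invariant $q_3$, and we hold the Heegaard genus fixed as well. The main point is that the genus added by a connected sum can be removed by a *negative definite* cobordism (Section 3).

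A second idea from [HW] gives the exact values in Theorem A: surgery on one auxiliary knot moves a whole path in the surgery graph into its hyperbolic part. Theorem B is in the spirit of the quasimorphisms that Gambaudo and Ghys [GG] obtain from signatures of braid closures.

## 2. Preliminaries

### Cobordisms

Cobordisms are smooth, compact, connected and oriented. A *2-handle cobordism* from $Y$ is obtained by attaching 2-handles to $Y\times[0,1]$. If $Y$ is a homology sphere, such a cobordism has $H_1=0$. Recall that $b^+$ is additive under gluing along rational homology spheres.

We use the following result from the preprint [DLM], with $P$ oriented as there.

**Theorem 2.1** ([DLM, Theorem 2]). The integer-valued invariant $q_3$ of homology spheres satisfies $q_3(\#^nP)=n$ for all $n\ge0$. If $W:Y\to Y'$ is a cobordism between homology spheres and $H_1(W;\mathbb Z)$ has no 2-torsion, then
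$$-b^+(W)\le q_3(Y')-q_3(Y)\le b^-(W).$$

The next lemma is standard; compare [DLM, Corollary 1].

**Lemma 2.2.** If $Y$ is a rational homology sphere and $d(Y,Y')=k$, there is a 2-handle cobordism $W:Y\to Y'$ with $b^+(W)\le k$.

*Proof.* Frame the $k$ components of the surgery link arbitrarily. Write each surgery coefficient as $a_1-1/(a_2-1/(a_3-\cdots))$, with integers $a_j$ and $a_j\le-2$ for $j\ge2$. Reverse slam-dunks replace the component by an $a_1$-framed copy of itself and a chain of small unknots with framings $a_2,a_3,\dots$.

Let $W$ be the trace of this integral surgery. The chains lie in disjoint balls, and they span a negative definite subspace of codimension $k$ in $H_2(W;\mathbb Q)$. ∎

### Handlebodies

Let $\Sigma$ be a closed oriented surface of genus $g$. A *filling* of $\Sigma$ is an oriented handlebody $A$ with an identification $\partial A=\Sigma$, up to diffeomorphism relative to the boundary. Put
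$$Y(A,B)=A\cup_\Sigma(-B).$$
The group $\mathrm{Mod}(\Sigma)$ acts transitively on fillings, and $Y(fA,fB)\cong Y(A,B)$. A *meridian* of $A$ is an essential simple closed curve on $\Sigma$ that bounds a disc in $A$. A *complete system of meridians* bounds $g$ disjoint discs that cut $A$ into a ball.

Let $H=H_1(\Sigma;\mathbb Z)$, with its intersection form. The kernel $L_A$ of $H\to H_1(A)$ is a *Lagrangian*, meaning an isotropic direct summand of rank $g$. We have $H_1(Y(A,B))=H/(L_A+L_B)$. Thus $Y(A,B)$ is a homology sphere exactly when $H=L_A\oplus L_B$.

We use two classical facts.

**(H1)** The stabilizer of $A$ in $\mathrm{Mod}(\Sigma)$ maps onto the stabilizer of $L_A$ in $\mathrm{Sp}(H)$ [Bi]. In particular, every basis of $L_A$ is represented by a complete system of meridians.

**(H2)** Let $c\subset\Sigma$ be a simple closed curve with Dehn twist $\tau_c$. Push $c$ into $A$, and let $\mu$ and $\lambda$ be its meridional and surface-framed slopes. Surgery with slope $\mu+k\lambda$ turns $A$ into $\tau_c^{\pm k}A$, where the sign depends only on conventions [Li].

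**Lemma 2.3.** Every manifold of Heegaard genus at most $g$ is within distance $g$ of a homology sphere of Heegaard genus at most $g$.

*Proof.* Write the manifold as $Y(A,B)$ with $\Sigma$ of genus $g$, and choose a Lagrangian $L'$ with $H=L_A\oplus L'$. Suppose $L_B\ne L'$. We show that one surgery in the interior of $B$ gives a filling $B'$ with
$$\operatorname{rank}(L_{B'}\cap L')>\operatorname{rank}(L_B\cap L').$$
After at most $g$ such steps the Lagrangian equals $L'$, which proves the lemma.

Choose $v\in L'\setminus L_B$. Then $U=L_B\cap v^\perp$ is a summand of $L_B$ of rank $g-1$. The saturation $L''$ of $U+\mathbb Zv$ is a Lagrangian containing both $L_B\cap L'$ and $v$.

By (H1), there is a complete system of meridians $m_1,\dots,m_g$ of $B$ such that $m_2,\dots,m_g$ represent a basis of $U$. Cutting along the discs bounded by $m_2,\dots,m_g$ gives a solid torus $V$ with $H_1(\partial V)=U^\perp/U$. The rank-one summand $L''/U$ determines a slope on $\partial V$. Surgery on the core of $V$ produces a solid torus in which this slope bounds a disc. Regluing the discs gives a filling $B'$ with $L_{B'}=L''$. ∎

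**Lemma 2.4.** If $Y(A,B)$ is a homology sphere, then $B=fB_0$ for some $f\in\mathcal I$ and some filling $B_0$ with $Y(A,B_0)=S^3$.

*Proof.* Choose $B^*$ with $Y(A,B^*)=S^3$. Both $L_{B^*}$ and $L_B$ are Lagrangian complements of $L_A$. Hence some symplectic automorphism fixes $L_A$ and takes $L_{B^*}$ to $L_B$. By (H1) it is induced by a mapping class $h$ that stabilizes $A$. Put $B_0=hB^*$. Then $Y(A,B_0)=S^3$ and $L_{B_0}=L_B$.

Choose $f$ with $fB_0=B$. It preserves $L_{B_0}$. By (H1), multiplying $f$ on the right by an element of the stabilizer of $B_0$ makes it act trivially on $H$. ∎

## 3. Lowering the genus by a negative definite cobordism

The link in the next lemma is familiar from the theory of Heegaard triples. What matters here is that the genus bound holds for *every* framing.

**Lemma 3.1.** Let $A,B,C$ be fillings of a surface $\Sigma$ of genus $g$. There is a $g$-component link $J\subset Y(A,B)\#Y(B,C)$ such that:

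1. some integral surgery on $J$ gives $Y(A,C)$;
2. every integral surgery on $J$ gives a manifold of Heegaard genus at most $g$.

In particular,
$$d\big(Y(A,B)\#Y(B,C),\,Y(A,C)\big)\le g. \tag{1}$$

*Proof.* Let $m_1,\dots,m_g$ be a complete system of meridians of $B$. Regard these curves as a link on the Heegaard surface $\Sigma\subset Y(A,C)$. Let $E$ be its exterior, with meridional slopes $\mu_i$ and surface-framed slopes $\lambda_i$.

Consider the Dehn filling $E(\lambda_1,\dots,\lambda_g)$. The surface $\Sigma\cap E$ is connected and planar, and has two boundary circles of slope $\lambda_i$ for each $i$. Capping these circles with meridian discs of the new solid tori gives a separating sphere. The discs cut each new solid torus into two 2-handles, one on each side of the sphere.

One side is therefore $A$ with 2-handles attached along the $m_i$. This is $A\cup(-B)$ minus a ball. The other side is $-C$ with 2-handles attached along the $m_i$, which is $B\cup(-C)$ minus a ball. Hence
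$$E(\lambda_1,\dots,\lambda_g)=Y(A,B)\#Y(B,C).$$

Let $J$ consist of the cores of the new solid tori. The integral slopes on $J$ are those meeting $\lambda_i$ once, namely $\mu_i+k_i\lambda_i$ with $k_i\in\mathbb Z$. By (H2), the corresponding surgery gives
$$Y\big(A,\ \tau_{m_1}^{\pm k_1}\cdots\tau_{m_g}^{\pm k_g}C\big).$$
This manifold has genus at most $g$, and it is $Y(A,C)$ when all $k_i=0$. ∎

**Proposition 3.2.** For every $n\ge1$ there are a rational homology sphere $M_n$ of genus at most two and a negative definite 2-handle cobordism $W_n:\#^nP\to M_n$.

*Proof.* The Poincaré sphere has genus two. Take $M_1=P$ and let $W_1$ be the product.

Suppose $M_n$ and $W_n$ have been constructed. Write $M_n=Y(A,B)$ in genus two. Since $\mathrm{Mod}(\Sigma)$ acts transitively on fillings, we can write $P=Y(B,C)$ with the same $B$. Let $J\subset M_n\#P$ be the two-component link of Lemma 3.1.

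Attach 2-handles along $J$. Because $M_n\#P$ is a rational homology sphere, the rational intersection form of the resulting cobordism is the rational linking matrix of the framed link $J$. Changing the framings adds arbitrary integers to the diagonal entries and leaves the other entries fixed. Choose the framings so that the matrix is negative definite.

Let $M_{n+1}$ be the outgoing boundary. It is a rational homology sphere because the matrix is nonsingular. It has genus at most two by Lemma 3.1.

To build $W_{n+1}$, first attach the handles of $W_n$ to $(\#^nP)\#P$, away from the last summand. Then attach the two handles along $J$. Both stages are negative definite and they meet in a rational homology sphere, so $W_{n+1}$ is negative definite. ∎

**Corollary 3.3.** For every $n\ge1$ there are a homology sphere $Z_n$ of genus at most two and a 2-handle cobordism $X_n:\#^{n+2}P\to Z_n$ with $b^+(X_n)\le2$. Moreover, $S_D(Z_n)\ge n$.

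*Proof.* By Lemma 2.3, choose a homology sphere $Z_n$ of genus at most two with $d(M_{n+2},Z_n)\le2$. Let $X_n$ be $W_{n+2}$ followed by the cobordism of Lemma 2.2. Then $b^+(X_n)\le 2$, so Theorem 2.1 gives $q_3(Z_n)\ge n$.

Lemma 2.2 also gives a 2-handle cobordism $Z_n\to S^3$ with $b^+\le S_D(Z_n)$. Applying Theorem 2.1 to it gives $q_3(Z_n)\le S_D(Z_n)$. ∎

This already shows that Heegaard genus does not bound surgery number.

## 4. Hyperbolicity and exact values

Let $d_{\mathcal C}$ be the metric on the curve graph of $\Sigma$, and let $\mathcal D(A)$ be the set of meridians of $A$. The *Hempel distance* of the splitting $Y(A,B)$ is $d_{\mathcal C}(\mathcal D(A),\mathcal D(B))$. For $g\ge2$ we use the following results.

**(C1)** The closure of $\mathcal D(A)$ in the space $\mathcal{PML}(\Sigma)$ of projective measured laminations is nowhere dense [Ma, Ke].

**(C2)** There is $K=K(g)$ such that every geodesic with endpoints in $\mathcal D(A)$ stays within distance $K$ of $\mathcal D(A)$ [MM2].

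**(C3)** There is $M=M(g)$ with the following property. If every vertex of a geodesic intersects the curve $c$ essentially, then the projection of the geodesic to the annular complex of $c$ has diameter at most $M$ [MM1, Theorem 3.1]. The twist $\tau_c$ acts isometrically on this complex, and $\tau_c^N$ moves each point a distance tending to infinity with $N$.

**(C4)** A manifold with a splitting of Hempel distance at least three is hyperbolic, by [He] and Perelman's geometrization theorem. If a genus $g$ splitting has distance greater than $2g$, then every Heegaard surface of genus at most $g$ is isotopic to the given one [ST].

Raising Hempel distance by twisting is a known technique; see for example [LM]. We need to do it for several splittings at once.

**Lemma 4.1.** Let $A,B_0,\dots,B_m$ be fillings of a surface of genus $g\ge2$, and let $R\ge K+2$. There are a separating curve $c$ and an integer $N$ such that every splitting $Y(\tau_c^NA,B_j)$ has Hempel distance at least $2R-2$.

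*Proof.* Let $\mathcal D$ be the union of $\mathcal D(A)$ and all the $\mathcal D(B_j)$. We first find a separating curve far from $\mathcal D$, by the argument of Kobayashi and Luo used in [He].

Attracting laminations of pseudo-Anosov maps are dense in $\mathcal{PML}(\Sigma)$. By (C1), some pseudo-Anosov map $h$ has attracting lamination $\Lambda\notin\overline{\mathcal D}$. Let $c_0$ be an essential separating curve. Then $h^kc_0\to\Lambda$.

Suppose that curves $x_k$ converge to $\Lambda$ and that $y_k$ is disjoint from $x_k$. Every limit point of the $y_k$ has intersection number zero with $\Lambda$. Since $\Lambda$ is filling and uniquely ergodic, $y_k\to\Lambda$. By induction, the same conclusion holds whenever $d_{\mathcal C}(x_k,y_k)$ is bounded. It follows that $d_{\mathcal C}(h^kc_0,\mathcal D)\to\infty$. Choose $c=h^kc_0$ with $d_{\mathcal C}(c,\mathcal D)\ge R$.

By (C2), a geodesic with both endpoints in $\mathcal D(A)$, or both in one $\mathcal D(B_j)$, stays at distance at least two from $c$. By (C3), each of these meridian sets has bounded projection to the annular complex of $c$. So for large $N$, the projection of $\mathcal D(\tau_c^NA)=\tau_c^N\mathcal D(A)$ is at distance greater than $M$ from the projection of every $\mathcal D(B_j)$.

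By (C3) again, every geodesic from $\mathcal D(\tau_c^NA)$ to $\mathcal D(B_j)$ has a vertex within distance one of $c$. Both of its endpoints are at distance at least $R$ from $c$, because $\tau_c$ fixes $c$. Its length is therefore at least $2R-2$. ∎

### Proof of Theorem A

Fix $g\ge2$ and $n\ge1$.

*Step 1: a path from $S^3$ to $Z_{n+1}$.* By Lemma 2.4 in genus two, $Z_{n+1}=Y(A,fB_0)$ with $Y(A,B_0)=S^3$ and $f\in\mathcal I$. The genus two Torelli group is generated by twists about separating curves [Po]. Write $f=t_1\cdots t_m$, where each $t_j$ is such a twist or its inverse, and put $B_j=t_1\cdots t_jB_0$.

The filling $B_j$ is the image of $B_{j-1}$ under a conjugate of $t_j$. Using (H2), we obtain the following.

- Each $B_j$ is obtained from $B_{j-1}$ by one surgery in its interior.
- Each $Y(A,B_j)$ is a homology sphere.
- $Y(A,B_0)=S^3$ and $Y(A,B_m)=Z_{n+1}$.

Stabilize all these splittings $g-2$ times along a fixed disc in $\Sigma$. This gives fillings of genus $g$, still denoted $A,B_0,\dots,B_m$, with the same three properties.

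*Step 2: making the path hyperbolic.* Choose $R\ge\max(K+2,g+2)$, take $c$ and $N$ from Lemma 4.1, and put
$$Y_j=Y(\tau_c^NA,B_j).$$
Since $c$ separates, $\tau_c$ acts trivially on homology, so each $Y_j$ is a homology sphere. Its splitting has distance at least $2R-2>2g$. By (C4), $Y_j$ is hyperbolic and has Heegaard genus exactly $g$.

*Step 3: the surgery numbers.* By (H2), $d(Y_j,Y(A,B_j))\le1$. Hence
$$S_D(Y_0)\le1,\qquad S_D(Y_m)\ge S_D(Z_{n+1})-1\ge n .$$
Also $d(Y_{j-1},Y_j)\le1$, so consecutive surgery numbers differ by at most one. Therefore $S_D(Y_j)=n$ for some $j$.

By (C4), the genus $g$ Heegaard surface of this manifold is unique up to isotopy. Its Hempel distance is therefore an invariant of the manifold, and it is at least $2R-2$. Letting $R\to\infty$ gives infinitely many examples.

*Step 4: rank and weight.* If $g=2$, then $\pi_1(Y_j)$ is a nontrivial perfect group generated by two elements $x,y$. It is not cyclic, so it has rank two. Its quotient by the normal closure of $x$ is cyclic and perfect, hence trivial. So it has weight one. ∎

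### Proof of Corollary C

Take $Y$ from Theorem A with genus two and $S_D(Y)=n$. By [BH], $Y$ is the double cover of $S^3$ branched over a link of bridge number at most three. Since $H_1(Y)=0$, this link is a knot of determinant one. Since $Y$ is hyperbolic, its bridge number is exactly three.

By the Montesinos trick [Mo], a rational tangle replacement changes the double branched cover by one Dehn surgery. At least $n$ replacements are therefore needed to reach the unknot. ∎

## 5. Random 3-manifolds

It is not known whether $q_3$ is additive under connected sum [DLM, Remark 2]. We first replace it by an invariant that is.

**Lemma 5.1.** There is a real-valued function $\varphi$ on homology spheres such that
$$\varphi(Y\#Y')=\varphi(Y)+\varphi(Y'),\qquad |\varphi(Y)-\varphi(Y')|\le d(Y,Y'),\qquad \varphi(Z_n)\ge n .$$

*Proof.* Let $\Theta$ be the homology cobordism group of homology spheres. Define
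$$\beta(Y)=\min\{\,b^+(W)\ :\ W:Y\to S^3,\ H_1(W;\mathbb Z)=0\,\}.$$
This is finite by Lemma 2.2, and it depends only on $[Y]\in\Theta$. Summing cobordisms along arcs shows that $\beta$ is subadditive. Theorem 2.1 gives $\beta(k[P])\ge k$ for $k\ge1$.

Put
$$\beta_\infty(x)=\lim_{k\to\infty}\frac{\beta(kx)}{k}=\inf_{k\ge1}\frac{\beta(kx)}{k}.$$
This function is nonnegative and subadditive, and $\beta_\infty(kx)=k\beta_\infty(x)$ for integers $k\ge0$. It therefore extends to a sublinear function on $\Theta\otimes\mathbb Q$.

Since $\beta_\infty([P])\ge1$, the functional $t[P]\mapsto t$ on the line $\mathbb Q[P]$ is bounded above by $\beta_\infty$. The Hahn–Banach theorem holds for real-valued $\mathbb Q$-linear functionals, with the usual proof. It gives a homomorphism $\varphi:\Theta\to\mathbb R$ with $\varphi(P)=1$ and $\varphi\le\beta_\infty\le\beta$.

Let $W:Y\to Y'$ be a cobordism between homology spheres with $H_1(W)=0$. Summing $W$ along an arc with $(-Y')\times[0,1]$ gives a cobordism from $Y\#(-Y')$ to $Y'\#(-Y')$. The latter manifold is homology cobordant to $S^3$. Hence
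$$\varphi(Y)-\varphi(Y')\le\beta([Y]-[Y'])\le b^+(W). \tag{2}$$

Applying (2) and Lemma 2.2 in both directions gives $|\varphi(Y)-\varphi(Y')|\le d(Y,Y')$. Applying (2) to the cobordism $X_n$ of Corollary 3.3 gives $(n+2)-\varphi(Z_n)\le2$. ∎

### Proof of Theorem B

Write the given splitting as $Y(A,B)$, so that $N_f=Y(A,fB)$. We will use the evident inequality $d(Y\#Z,Y'\#Z)\le d(Y,Y')$.

*Part 1.* Put $Y_f=Y(B,fB)$. By Lemma 2.3, choose a homology sphere $\widehat Y_f$ with $d(Y_f,\widehat Y_f)\le g$. Define
$$Q(f)=\varphi(\widehat Y_f).$$

Apply (1) to the fillings $B$, $fB$, $fhB$. Since $Y(fB,fhB)\cong Y_h$, we get $d(Y_f\#Y_h,Y_{fh})\le g$. Hence $d(\widehat Y_f\#\widehat Y_h,\widehat Y_{fh})\le4g$, and Lemma 5.1 gives
$$|Q(fh)-Q(f)-Q(h)|\le4g. \tag{3}$$
Thus $Q$ is a quasimorphism.

Next apply (1) to $A$, $B$, $fB$. This gives $d(Y(A,B)\#Y_f,N_f)\le g$, so
$$d(\widehat Y_f,N_f)\le C:=2g+S_D(Y(A,B)).$$
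Therefore $|Q(f)|\le S_D(\widehat Y_f)\le S_D(N_f)+C$.

It remains to show that $Q$ is unbounded on $\mathcal I$. Apply Lemma 2.4 to a genus $g$ splitting of $Z_n$. Since $\mathrm{Mod}(\Sigma)$ acts transitively on fillings and $\mathcal I$ is normal, we may arrange that
$$Z_n=Y(A_n,f_nB),\qquad Y(A_n,B)=S^3,\qquad f_n\in\mathcal I .$$
Then (1) gives $d(Y_{f_n},Z_n)\le g$. Hence $Q(f_n)\ge\varphi(Z_n)-2g\ge n-2g$.

*Part 2.* Choose $f\in\mathcal I$ with $Q(f)\ge4g+1$. By (3),
$$Q(f^k)\ge kQ(f)-4g(k-1)\ge k.$$
Now apply Part 1.

*Part 3.* We use the central limit theorem of Björklund and Hartnick [BjH, Theorem 1.1]. For a quasimorphism $Q$ on a countable group and a finitely supported probability measure $\nu$, it gives constants $\ell$ and $\sigma\ge0$ such that
$$\xi_L=\frac{Q(w_L)-L\ell}{\sqrt L}$$
converges in distribution to a centered Gaussian of variance $\sigma^2$. Moreover, $\sigma>0$ unless there is a constant $C'$ with
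$$|Q(f)-L\ell|\le C'\quad\text{for all }L\text{ and all }f\in\operatorname{supp}\nu^{*L}. \tag{4}$$

Suppose (4) holds. The semigroup generated by $\operatorname{supp}\nu$ is a group, so the identity lies in $\operatorname{supp}\nu^{*r}$ for some $r\ge1$. It then lies in $\operatorname{supp}\nu^{*rk}$ for all $k$, which forces $\ell=0$. Now (4) says that $Q$ is bounded on a subgroup containing $\mathcal I$, contradicting Part 1. Hence $\sigma>0$.

If $S_D(N_{w_L})\le\varepsilon\sqrt L$, then $|Q(w_L)|\le\varepsilon\sqrt L+C$. In that case $\xi_L$ lies in a deterministic interval of length $2\varepsilon+2C/\sqrt L$. The distribution functions of the $\xi_L$ converge uniformly, because their limit is continuous. The limiting density is at most $1/(\sigma\sqrt{2\pi})$. Therefore
$$\limsup_{L\to\infty}\mathbb P\big(S_D(N_{w_L})\le\varepsilon\sqrt L\big)\le\frac{2\varepsilon}{\sigma\sqrt{2\pi}}\le\frac{\varepsilon}{\sigma}.\qquad∎$$
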